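\documentclass{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Global wellposedness for quasi-periodic Benjamin--Ono]{Global wellposedness of the Benjamin--Ono equation with quasi-periodic data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Benjamin--Ono equation is globally wellposed for quasi-periodic data in $L^2$. There is no restriction on the size of the data, the number $d$ of frequencies, or their arithmetic. We also determine, up to one endpoint, the Sobolev spaces in which wellposedness holds. Each frequency vector $\omega$ has an explicit threshold $s(\omega)\in[\frac d2,\frac{d+1}2]$. The equation is globally wellposed in $H^s$ for $s>s(\omega)$, and it is illposed for $0<s<s(\omega)$ and for $s<0$. The main tool is G\'erard's explicit formula, read as a linear evolution equation in the frequency variable.
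\end{abstract}

\maketitle

\section{Introduction}

We study the Benjamin--Ono equation
\begin{equation}\label{BO}
u_t+Hu_{xx}=\partial_x(u^2),\qquad u(0)=u_0,
\end{equation}
a model for long internal waves in a deep stratified fluid \cite{Ben}, with real quasi-periodic data. For periodic or decaying data it is globally wellposed in $H^s$ for all $s>-\frac12$ \cite{GKT,KLV}.

A quasi-periodic function with frequency vector $\omega\in\R^d$ has the form $x\mapsto g(\omega x)$, where $g$ is a function on $\T^d=\R^d/2\pi\Z^d$. We work with $g$ throughout. Thus \eqref{BO} is posed on $\T^d$, with
\[
\partial_x=\omega\cdot\nabla,\qquad D=-i\partial_x,\qquad H=-i\operatorname{sgn}D,
\]
and $H^s$ means $H^s(\T^d,\R)$. The entries of $\omega$ need not be rationally independent.

The conservation laws of \eqref{BO} survive in this setting, but they involve only derivatives in the direction $\omega$. They therefore do not control the Sobolev norms needed to iterate a local theory. This obstacle to global existence is discussed in \cite{AA,Pap}.

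Our results are stated in terms of the number of slowly varying modes. Put
\begin{equation}\label{threshold}
\nu(M)=\#\{n\in\Z^d:|n|\le M,\ |\omega\cdot n|\le 1/M\},\qquad
s(\omega)=1+\limsup_{M\to\infty}\frac{\log\nu(M)}{2\log M}.
\end{equation}

\begin{theorem}\label{main}
Let $d\ge2$ and $\omega\in\R^d\setminus\{0\}$. For each $u_0\in C^\infty(\T^d,\R)$ there is a unique solution $u\in C^\infty(\R\times\T^d)$ of \eqref{BO}.

Suppose $s=0$ or $s>s(\omega)$. For every $T>0$, the map $u_0\mapsto u$ has a unique continuous extension $H^s\to C([-T,T],H^s)$. The extended flow is a one-parameter group, conserves the $L^2$-norm, and solves \eqref{BO} in the sense of distributions. If $s>s(\omega)$, there is $C=C(s,\omega)$ such that for all $u_0\in H^s$, $\tilde u_0\in L^2$ and $t\in\R$,
\begin{align}
\|u(t)\|_{H^s}&\le C(1+|t|+\|u_0\|_{H^s})^C,\label{growth}\\
\|u(t)-\tilde u(t)\|_{L^2}&\le C(1+|t|+\|u_0\|_{H^s})^C\|u_0-\tilde u_0\|_{L^2}.\label{lip}
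\end{align}
\end{theorem}

Except possibly for $s=s(\omega)$, no other value of $s$ is admissible.

\begin{theorem}\label{ill}
Let $d\ge2$, $\omega\in\R^d\setminus\{0\}$ and $t\ne0$.
\begin{enumerate}
\item If $0<s<s(\omega)$, then for every $\eps>0$ there is a smooth solution with $\|u_0\|_{H^s}\le\eps$ and $\|u(t)\|_{H^s}\ge1/\eps$.
\item If $s<0$, then for some $m\in\Z^d$ the map $u_0\mapsto\hat u(t,m)$ on smooth data is discontinuous in the topology of $H^s$.
\end{enumerate}
\end{theorem}

We always have $\frac d2\le s(\omega)\le\frac{d+1}2$, and $s(\omega)=\frac d2$ for almost every $\omega$. For two incommensurable frequencies,
\[
s(\omega)=\frac32-\frac1\mu,
\]
where $\mu\in[2,\infty]$ is the irrationality measure of $\omega_1/\omega_2$. See Section \ref{sec:dioph}.

Our estimates in $L^2$ do not depend on $d$ or $\omega$, so infinitely many frequencies may be allowed. Let $B^2$ be the Besicovitch space: the completion of the real trigonometric polynomials on $\R$, with arbitrary real frequencies, in the mean-square norm.

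\begin{corollary}\label{besi}
For every $T>0$, the data-to-solution map extends continuously from trigonometric polynomials to a map $B^2\to C([-T,T],B^2)$.
\end{corollary}

We compare these statements with earlier work. Aitzhan and Ambrose \cite{AA} proved local wellposedness for $s>\frac d2+1$ by the energy method. Papenburg \cite{Pap} took $d=2$ and combined Tao's gauge transform \cite{Tao} with quasi-periodic Strichartz estimates. He constructed solutions on $[0,1]$ for data that are small in an anisotropic space $Y^\sigma_\omega\subset L^2$, $\sigma>\frac78$. When $\mu=2$, this covers small data in $H^s$ for $s>\frac{15}8$. Schippa \cite{Sch} then used short-time bilinear estimates to obtain wellposedness on $[0,1]$ for small data in $H^s$, $s>\frac{d+1}2$. The title of the preprint \cite{Wang}, whose text we have not seen, announces a long-time result.

Theorem \ref{main} removes the smallness assumptions and the restriction on time. For $d=2$ and $\mu=2$, it lowers the thresholds $\frac{15}8$ and $\frac32$ to the optimal value $1$. Its case $s=0$ applies to all data in $Y^\sigma_\omega$. The solutions of \cite{Pap} are limits of smooth ones, so they agree with ours on $[0,1]$.

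Some questions remain. We do not treat $s=s(\omega)$. As in \cite{Pap}, uniqueness of rough solutions is understood among limits of smooth solutions. We also do not extend to large data the estimates that \cite{Pap} proves for general data in $Y^\sigma_\omega$, namely the anisotropic, Lipschitz and $L^4_tL^\infty$ bounds.

We now outline the proof. It rests on the explicit formula of G\'erard \cite{G} for periodic solutions; see \cite{GGM} for a survey of its applications. Fix $t$ and write
\[
P_\lambda=1_{(\lambda,\infty)}(D),\qquad V=u_0,\qquad W_\lambda(\theta)=W(\theta+2t\lambda\omega)\quad\text{for any function }W.
\]
We rewrite G\'erard's formula as the \emph{linear} equation
\begin{equation}\label{ODE}
\partial_\lambda v=2it\,P_\lambda V_\lambda P_\lambda v,\qquad\lambda\ge0.
\end{equation}
If $v(0)=u_0$, then the mode $n$ of $v$ stops moving at $\lambda=\omega\cdot n$, and its final value is $e^{it(\omega\cdot n)^2}\hat u(t,n)$. This formulation makes sense for every $\omega$, and derivatives transverse to $\omega$ commute with $P_\lambda$.

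To use \eqref{ODE} up to $\lambda=\infty$, we need $P_\lambda u(t)$ to decay. This follows from the conservation laws, once we have bounded $u(t)$ in $L^2$ on unit intervals of the line. For the $L^2$ theory we follow a whole family of nearly orthonormal functions through the formula. The Lieb--Thirring inequality \cite{LT} controls the density of this family, so the data enter only through their $L^2$-norm. For the $H^s$ theory we prove a local smoothing estimate for \eqref{ODE} on long intervals, using multipliers in the manner of Kato \cite{Kato}.

The threshold has a simple origin. Over a unit time, the modes counted by $\nu(M)$ look constant to a wave of frequency $M$. They shift its phase by Galilean invariance, as in the work of Koch and Tzvetkov \cite{KT}. When $s<s(\omega)$, these modes can have small $H^s$-norm and large transverse gradient.

\subsection{Organization of paper}
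Section \ref{sec:not} fixes notation. Section \ref{sec:per} contains estimates for periodic solutions that are uniform in the period. In Section \ref{sec:L2} we construct global smooth solutions and treat $s=0$. The a-priori bound for $s>s(\omega)$ is proved in Section \ref{sec:apriori}, and Section \ref{sec:finish} completes the proof of Theorem \ref{main}. Section \ref{sec:ill} proves Theorem \ref{ill}, and Section \ref{sec:dioph} computes $s(\omega)$.

\section{Notation and basic properties}\label{sec:not}

Tori and circles carry their probability measures, and $\|\cdot\|$ is the $L^2$-norm. We write $\la a\ra=(1+|a|^2)^{1/2}$ and $\Pi=1_{[0,\infty)}(D)$. The map $u\mapsto cu(c^2t,\theta)$ takes solutions for $\omega$ to solutions for $c\omega$. By Lemma \ref{basic}(1) below, $s(c\omega)=s(\omega)$. We therefore assume $|\omega|=1$.

A \emph{leaf} is a curve $x\mapsto\theta+\omega x$. We call $\omega$ \emph{rational} if it is a multiple of an integer vector. In that case the leaves are circles of length $2\pi/\delta$ with $\delta\le1$, and functions of $D$ act leaf by leaf. Moreover, $\|f\|^2$ is the average of the squared norms of $f$ on the leaves. For any $\omega$, set
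\[
\|f\|_{(M)}^2=\sup_\theta\int_0^M|f(\theta+\omega x)|^2\,dx.
\]
On a circle, the supremum is taken over all intervals of length $M$.

Let $\Delta_M$, $M=1,2,4,\dots$, be the usual smooth Littlewood--Paley projections on $\T^d$. Their symbols are even and supported in $M/2\le|n|\le2M$ (in $|n|\le2$ if $M=1$). Their kernels on $\R^d$ satisfy $\int|k_M(y)|(1+M|y|)\,dy\lesssim1$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item If $\mathcal K\subset\R^d$ is a symmetric convex body, then $\#(2\mathcal K\cap\Z^d)\lesssim_d\#(\mathcal K\cap\Z^d)$.
\item If $F=|f|^2$ is a trigonometric polynomial of degree $O(M)$, then
\[
\|f\|_{(1)}^2\lesssim M^{d-1}\|f\|^2,\qquad\|f\|_{(M)}^2\lesssim M\nu(M)\|f\|^2.
\]
\item On $\T^d$ or on a circle, $\|Wf\|^2\lesssim\|W\|_{(1)}^2\big(\|f\|^2+\|f\|\,\|(D-\lambda)f\|\big)$ for all $\lambda\in\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), cover $2\mathcal K$ by $O_d(1)$ translates of $\frac12\mathcal K$. Differences of points in one translate lie in $\mathcal K$.

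For (2), choose a Schwartz function $\chi\ge1_{[0,1]}$ with $\hat\chi$ supported in $[-1,1]$. Since $|\hat F(n)|\le\|f\|^2$,
\[
\int\chi(x/L)F(\theta+\omega x)\,dx\lesssim L\,\#\{|n|\lesssim M:|\omega\cdot n|\le1/L\}\,\|f\|^2.
\]
Take $L=1$ and $L=M$, and use (1).

For (3), apply the Sobolev inequality on $[0,1]$ to $e^{-i\lambda x}f(\theta+\omega x)$ and average in $\theta$.
\end{proof}

Fix $s>\frac d2$ and $\alpha\in(\frac12,1)$ with $\alpha<s-\frac{d-1}2$. By Lemma \ref{basic}(2),
\begin{equation}\label{data}
\|u_0\|_{L^\infty}+\sum_MM^\alpha\big(\|\Delta_Mu_0\|_{(1)}+\|\Pi\Delta_Mu_0\|_{(1)}+M^{-1}\|D\Pi\Delta_Mu_0\|_{(1)}\big)\lesssim\|u_0\|_{H^s}.
\end{equation}
The symbol $\CC$ stands for a quantity $C(1+|t|+\|u_0\|_{H^s})^C$ that may change from line to line. Here $C$ depends on $d$ and on the regularity indices in use. It depends on $\omega$ only from Section \ref{sec:apriori} on.

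The generator in \eqref{ODE} is strongly measurable in $\lambda$, bounded, and skew-adjoint on $L^2$. Thus \eqref{ODE} has a unitary propagator, and its solutions are Lipschitz in $\lambda$. For smooth $u_0$ the generator is also bounded on each $H^k$.

\section{Preliminaries: periodic solutions}\label{sec:per}

In this section $u$ is a smooth solution of \eqref{BO} on a circle of length $2\pi/\delta$, $0<\delta\le1$. No constant depends on $\delta$. On the Hardy space $L^2_+=\Pi L^2$ we use the shift $Sf=e^{i\delta x}f$ and the self-adjoint Lax operator
\[
L_uf=Df-\Pi(uf),\qquad f\in H^1_+=H^1\cap L^2_+.
\]

\subsection{G\'erard's identities}

\begin{proposition}[G\'erard {\cite[Section 2]{G}}]\label{gerard}
For each $t$ there is a unitary operator $U$ on $L^2_+$ such that
\[
UL_{u_0}=L_{u(t)}U,\qquad U1=1,\qquad U\Pi u_0=\Pi u(t),\qquad U^*SU=S\Theta,
\]
where $\Theta=e^{it\delta(2L_{u_0}+\delta)}$.
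\end{proposition}

In \cite{G} one has $\delta=1$ and the time variable is $\tau=-t$. Our $U$ is the operator $U(\tau)e^{i\tau L_{u_0}^2}$ of that paper, and general $\delta$ follows by scaling. Proposition \ref{gerard} gives
\begin{equation}\label{iterates}
(\Theta^*S^*)^kf=U^*S^{*k}Uf,\qquad\la(\Theta^*S^*)^kf,1\ra=\widehat{Uf}(k\delta).
\end{equation}

\begin{lemma}\label{formula}
Let $v$ solve \eqref{ODE} on the circle, with $V_\lambda=u_0(\cdot+2t\lambda)$ and $v(0)=f\in L^2_+$. Set
\[
w(\lambda)=e^{-it\Phi_\lambda(D)}v(\lambda),\qquad\Phi_\lambda(\xi)=2\int_0^\lambda(\xi-\mu)_+\,d\mu.
\]
\begin{enumerate}
\item If $k\delta\le\lambda\le(k+1)\delta$, then $S^{*(k+1)}w(\lambda)$ is the image of $U^*S^{*(k+1)}Uf$ under a unitary function of $L_{u_0}$.
\item If $0\le\xi\le\lambda$, then $\hat v(\lambda,\xi)=e^{it\xi^2}\widehat{Uf}(\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By density we may take $f$ smooth. We have $\Phi_\lambda(\xi)=2\lambda\xi-\lambda^2$ for $\xi>\lambda$, so
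\[
\partial_\lambda w=-2itP_\lambda(D-\lambda-u_0)P_\lambda w.
\]
For $k\delta<\lambda<(k+1)\delta$ we have $P_\lambda=S^{k+1}S^{*(k+1)}$. On this interval $S^{*(k+1)}w$ therefore evolves with generator $-2it(L_{u_0}+(k+1)\delta-\lambda)$. The propagator across the whole interval is $\Theta^*$. By induction, $S^{*k}w(k\delta)=(\Theta^*S^*)^kf$, and (1) follows from \eqref{iterates}.

The mode $\xi=k\delta$ of $w$ is constant for $\lambda\ge\xi$, and there $\Phi_\lambda(\xi)=\xi^2$. Now \eqref{iterates} gives (2).
\end{proof}

\subsection{Uniformly local bounds and tangential regularity}

\begin{lemma}\label{uloc}
For $f\in H^1_+$ and $y\ge1$,
\[
\|Uf\|_{(1)}\lesssim y^{1/2}\la t\ra\big((1+\|u_0\|_{L^\infty})\|f\|_{(1)}+y^{-1}\|Df\|_{(1)}\big).
\]
\end{lemma}

\begin{proof}
Fix $x_0$ and let $a=e^{-\delta(y+ix_0)}$. The operator $(1-aS)^{-1}$ is multiplication by $k(x)=(1-ae^{i\delta x})^{-1}$. We have $\frac{|a|}{1-|a|}\le\frac1{\delta y}$, and hence $|k'|\le|k|/y$. By Proposition \ref{gerard},
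\[
U^*kU=(1-aS\Theta)^{-1}=k+(1-aS\Theta)^{-1}aS(\Theta-1)k.
\]
Since $\|(\Theta-1)g\|\le|t|\delta\|(2L_{u_0}+\delta)g\|$, we obtain
\[
\|kUf\|\le\|kf\|+\frac{|t|}y\|(2L_{u_0}+\delta)(kf)\|\lesssim\la t\ra\big((1+\|u_0\|_{L^\infty})\|kf\|+y^{-1}\|kDf\|\big).
\]
Finally, for periodic $g$ the Poisson formula reads
\[
(1-|a|^2)\|kg\|^2=\frac1\pi\int_\R\frac{y\,|g(x)|^2}{(x-x_0)^2+y^2}\,dx.
\]
The right side is $\lesssim\|g\|_{(1)}^2$ and $\gtrsim y^{-1}\int_{x_0}^{x_0+1}|g|^2$.
\end{proof}

\begin{lemma}\label{tang}
Let $A=1+\|u_0\|_{(1)}+\|u(t)\|_{(1)}$. For $r\ge0$ and every solution $v$ of \eqref{ODE},
\begin{gather}
\|\la D\ra^ru(t)\|\lesssim_r\|\la D\ra^ru_0\|+A^{C_r},\label{tang1}\\
\int_0^\infty\|\la D-\lambda\ra^{-\alpha}P_\lambda v(\lambda)\|^2\,d\lambda\lesssim_\alpha A^C\|v(0)\|^2.\label{tang2}
\end{gather}
\end{lemma}

\begin{proof}
In this proof $u$ denotes either $u_0$ or $u(t)$. Let $\kappa$ be a large multiple of $A^2$. By Lemma \ref{basic}(3), $\|uf\|\le\frac12\|(D+\kappa)f\|$ on $H^1_+$. The L\"owner--Heinz inequality then gives
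\begin{equation}\label{heinz}
\big\||L_u+\kappa|^\gamma f\big\|\sim\|(D+\kappa)^\gamma f\|,\qquad-1\le\gamma\le1.
\end{equation}

Write $r=m+\gamma$ with $m$ an integer and $0\le\gamma<1$. By Proposition \ref{gerard}, the quantity
\[
\big\||L_u+\kappa|^\gamma(L_u+\kappa)^m\Pi u\big\|
\]
has the same value at times $0$ and $t$. By the Leibniz rule, $(L_u+\kappa)^m\Pi u-(D+\kappa)^m\Pi u$ is a finite sum of terms
\[
R=\pm\kappa^b\,\Pi\big(D^{a_1}u\;\Pi(D^{a_2}u\cdots\Pi D^{a_j}u)\big),\qquad j\ge2,\quad b+\textstyle\sum a_i=m+1-j.
\]
We claim that, with $\eps=1/(4r+2)$,
\begin{equation}\label{rem}
\|(D+\kappa)^\gamma R\|\lesssim A^C\|\la D\ra^ru\|^{1-\eps}.
\end{equation}
Split each factor into dyadic pieces $u_N$, $N\ge1$. They satisfy
\[
\|D^au_N\|_{L^\infty}\lesssim AN^{a+1/2},\qquad\|D^au_N\|\lesssim N^{a-r}\|\la D\ra^ru\|.
\]
Let $N$ be the highest frequency present. Place that factor in $L^{2/(1-\eps)}$ and interpolate between the two bounds. Place the other factors in $L^{2(j-1)/\eps}\supset L^\infty$ and sum over their frequencies. Every partial product lies in some $L^p$ with $2\le p<\infty$, where $\Pi$ is bounded. The resulting power of $N$ is at most
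\[
\gamma+(m+1-j)+\frac{j-1}2-r(1-\eps)+\frac\eps2=-\frac{j-1}2+\frac14\le-\frac14.
\]
Summing in $N$ proves \eqref{rem}. Now \eqref{tang1} follows from \eqref{heinz}, \eqref{rem} and Young's inequality.

For \eqref{tang2} we may assume $v(0)=f\in L^2_+$. Let $k\delta\le\lambda<(k+1)\delta$. By Lemma \ref{formula}(1) and two applications of \eqref{heinz},
\begin{align*}
\|\la D-\lambda\ra^{-\alpha}P_\lambda v\|&\lesssim\kappa\big\||L_{u_0}+\kappa|^{-\alpha}U^*S^{*(k+1)}Uf\big\|\\
&=\kappa\big\||L_{u(t)}+\kappa|^{-\alpha}S^{*(k+1)}Uf\big\|\lesssim\kappa\|(D+\kappa)^{-\alpha}S^{*(k+1)}Uf\|.
\end{align*}
Square, multiply by $\delta$, and sum in $k$. Each Fourier coefficient of $Uf$ receives a weight of at most $\kappa^2\delta\sum_{i\ge0}(i\delta+\kappa)^{-2\alpha}\lesssim\kappa^2$.
\end{proof}

\subsection{Stability in $L^2$}

Call a finite family $\mathbf f=(f_j)$ in $H^1_+$ \emph{admissible} if $\sum_j|\la g,f_j\ra|^2\le\|g\|^2$ for all $g\in L^2_+$. Its density and energy are
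\[
\varrho=\delta\sum_j|f_j|^2,\qquad E(\mathbf f)=\delta\sum_j\la(D+\delta)f_j,f_j\ra.
\]
The first inequality below is of Lieb--Thirring type, and its proof is due to Rumin \cite{Rum}.

\begin{lemma}\label{LT}
An admissible family satisfies $\|\varrho\|^2\le6E(\mathbf f)$. If $Z$ is one of $U$, $U^*$, $S^*$, $e^{i\tau L_{u_0}}$, then $Z\mathbf f$ is admissible and $E(Z\mathbf f)\le3E(\mathbf f)+12\|u_0\|^2$. The same holds with $S^*$ replaced by any of its powers.
\end{lemma}

\begin{proof}
For $e>0$, let $\varrho_e^-$ and $\varrho_e^+$ be the densities of the projections of $\mathbf f$ onto $D+\delta\le e$ and $D+\delta>e$. The first projection has rank at most $e/\delta$, so admissibility gives $\varrho_e^-\le e$ pointwise. Also $\sqrt\varrho\le\sqrt{\varrho_e^-}+\sqrt{\varrho_e^+}$. Hence
\[
E(\mathbf f)=\int\!\!\int_0^\infty\varrho_e^+\,de\ge\int\!\!\int_0^\infty(\sqrt\varrho-\sqrt e)_+^2\,de=\tfrac16\|\varrho\|^2.
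\]
It follows that $|\int u\varrho|\le\frac12E+3\|u\|^2$, and so
\[
\tfrac12E-3\|u\|^2\le\delta\sum_j\la(L_u+\delta)f_j,f_j\ra\le\tfrac32E+3\|u\|^2.
\]
The unitary operators listed intertwine Lax operators whose potentials have norm $\|u_0\|$, which gives the bound for them. Powers of $S^*$ do not increase $E$. Contractions preserve admissibility.
\end{proof}

\begin{proposition}\label{stab}
Let $u,\tilde u$ be smooth solutions on a circle of any length. Let $g$ be a real trigonometric polynomial on that circle with $\sum_\xi(1+|\xi|)|\hat g(\xi)|\le G$. Put $B=1+\|u_0\|+\|\tilde u_0\|$. For $0<\eps\le1$,
\[
\|u(t)-\tilde u(t)\|^2\lesssim\|u_0-g\|^2+\|\tilde u_0-g\|^2+G^2\la t\ra^2\big(\eps^{-4}B\|u_0-\tilde u_0\|+\eps^2B^2\big).
\]
\end{proposition}

\begin{proof}
Replacing the period by a multiple, we may assume $\delta\le\eps$. Objects associated with $\tilde u$ carry a tilde. Let $f=\Pi g/G$, so that $\|f\|_{L^\infty}\le1$ and $\|Df\|\le1$. Since $U$ and $\tilde U$ are unitary, it suffices to prove
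\begin{equation}\label{stabgoal}
\|(U-\tilde U)f\|^2\lesssim\la t\ra^2\big(\eps^{-4}B\|u_0-\tilde u_0\|+\eps^2B^2\big).
\end{equation}
Let $f_j=S^jf$ for $0\le j<J=\lfloor\eps/\delta\rfloor$. This family is admissible by Bessel's inequality, and its energy is at most $2$.

\emph{Low frequencies.} Put $g_{k,j}=(\Theta^*S^*)^kf_j$ and
\[
e_k=\delta\sum_j\|g_{k,j}-\tilde g_{k,j}\|^2,\qquad c_k=\delta\sum_j|\la g_{k,j}-\tilde g_{k,j},1\ra|^2\le e_k.
\]
Consider $a_j(\tau)=e^{-i\tau L_{u_0}}S^*g_{k,j}$ and its analogue $\tilde a_j(\tau)$. The quantity $\delta\sum_j\|a_j-\tilde a_j\|^2$ equals $e_k-c_k$ at $\tau=0$, and it equals $e_{k+1}$ at $\tau=2t\delta$.

By \eqref{iterates}, $a_j=e^{-i\tau L_{u_0}}S^*U^*S^{*k}Uf_j$. Lemma \ref{LT} therefore bounds the densities of $(a_j)$ and $(\tilde a_j)$ by $O(B)$ in $L^2$, uniformly in $k$ and $\tau$. Since $\frac d{d\tau}\la a_j,\tilde a_j\ra=i\la(u_0-\tilde u_0)a_j,\tilde a_j\ra$,
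\[
\Big|\frac d{d\tau}\,\delta\sum_j\|a_j-\tilde a_j\|^2\Big|\le2\int|u_0-\tilde u_0|\sqrt{\varrho\tilde\varrho}\lesssim B\|u_0-\tilde u_0\|.
\]
Thus $e_{k+1}\le e_k-c_k+C|t|\delta B\|u_0-\tilde u_0\|$. As $e_0=0$, summation and \eqref{iterates} give
\[
\delta\sum_j\|(1-P_\Lambda)(U-\tilde U)f_j\|^2=\sum_{k\delta\le\Lambda}c_k\lesssim|t|\Lambda B\|u_0-\tilde u_0\|.
\]

\emph{High frequencies.} By Lemma \ref{LT}, $\delta\sum_j\|P_\Lambda Uf_j\|^2\lesssim B^2/\Lambda$, and likewise for $\tilde U$. Taking $\Lambda=\eps^{-3}$ and using $J\delta\ge\eps/2$, we find $j<J$ with
\[
\|(U-\tilde U)f_j\|^2\lesssim|t|\eps^{-4}B\|u_0-\tilde u_0\|+\eps^2B^2.
\]

\emph{Return to $f$.} We have $S^jUf=U(S\Theta)^jf$, and by telescoping
\[
\|(S\Theta)^jf-S^jf\|\le\sum_{i<j}|t|\delta\|(2L_{u_0}+\delta)S^if\|\lesssim|t|\eps B.
\]
The same holds for $\tilde U$. Since $S$ is an isometry, $\|(U-\tilde U)f\|\le\|(U-\tilde U)f_j\|+C|t|\eps B$. This proves \eqref{stabgoal}.
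\end{proof}

\section{Global smooth solutions and wellposedness in $L^2$}\label{sec:L2}

We return to $\T^d$ and an arbitrary unit vector $\omega$.

\begin{proposition}\label{smooth}
Smooth real data have a unique global smooth solution $u$. Fix $t$, and let $v$ solve \eqref{ODE} with $v(0)=u_0$.
\begin{enumerate}
\item[(a)] If $0\le\omega\cdot n\le\lambda$, then $\hat u(t,n)=e^{-it(\omega\cdot n)^2}\hat v(\lambda,n)$. Moreover $\|P_\lambda v(\lambda)\|=\|P_\lambda u(t)\|$.
\item[(b)] For $r\ge0$, $\|\la D\ra^ru(t)\|\lesssim\|\la D\ra^ru_0\|+\CC$.
\item[(c)] Every solution $f$ of \eqref{ODE} satisfies $\int_0^\infty\|\la D-\lambda\ra^{-\alpha}P_\lambda f\|^2\,d\lambda\le\CC\|f(0)\|^2$.
\item[(d)] For every $k$, $\sup_\lambda\|v(\lambda)\|_{H^k}<\infty$.
\item[(e)] Let $\tilde u$ be another smooth solution with $\|u_0-\tilde u_0\|\le1$. Let $g$ be a real trigonometric polynomial and $G=\sum_n(1+|\omega\cdot n|)|\hat g(n)|$. Then, with an absolute constant,
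\[
\|u(t)-\tilde u(t)\|\lesssim\|u_0-g\|+\|\tilde u_0-g\|+G\la t\ra(1+\|u_0\|)\|u_0-\tilde u_0\|^{1/6}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The energy method gives a unique smooth solution on a maximal time interval, and this solution continues as long as its Sobolev norms stay bounded; see \cite{AA}. That argument uses only that $H\partial_x^2$ is a skew-adjoint Fourier multiplier, so it applies to every $\omega$. The solution conserves $\|u\|$ and the Fourier coefficients with $\omega\cdot n=0$. Since $u$ is real, $\|P_0u(t)\|=\|P_0u_0\|=\|P_0v(\lambda)\|$. The second statement in (a) therefore follows from the first.

\emph{Rational $\omega$.} On each leaf $u$ is a periodic solution, so Lemma \ref{formula} gives (a). Apply Lemma \ref{uloc} with $f=\Pi\Delta_Mu_0$ and $y=M$, and sum using \eqref{data}. This gives $\|\Pi u(t)\|_{(1)}\le\CC$. On each leaf, $u$ equals $2\operatorname{Re}\Pi u$ minus the mean of $\Pi u$, so $\|u(t)\|_{(1)}\le\CC$. Averaging Lemma \ref{tang} over the leaves gives (b) and (c). Averaging Proposition \ref{stab}, and then taking $\eps=\|u_0-\tilde u_0\|^{1/6}$, gives (e).

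Let $k>\frac d2+1$ be an integer. Since $\la\nabla\ra^k$ commutes with $P_\lambda$, the standard commutator estimate and interpolation give
\begin{align*}
\frac d{d\lambda}\|v\|_{H^k}&\le2|t|\big\|[\la\nabla\ra^k,V_\lambda]P_\lambda v\big\|\lesssim|t|\|u_0\|_{H^k}\|P_\lambda v\|_{H^{k-1}}\\
&\le|t|\|u_0\|_{H^k}\|P_\lambda u(t)\|^{1/k}\|v\|_{H^k}^{1-1/k}.
\end{align*}
By (b) with $r=k+1$, the function $\|P_\lambda u(t)\|^{1/k}$ is integrable in $\lambda$. This proves (d), with a bound that is independent of $\omega$ and locally uniform in $t$. By (a), $\|u(t)\|_{H^k}\le2\sup_\lambda\|v(\lambda)\|_{H^k}$. Hence $u$ is global.

\emph{General $\omega$.} Choose rational unit vectors $\omega_j\to\omega$, and let $u_j$ be the corresponding solutions with data $u_0$. On bounded time intervals, $u_j$ and $\partial_tu_j$ are bounded in every $H^k$. By compactness and uniqueness, $u_j$ converges in every $C([-T,T],H^k)$ to a smooth solution for $\omega$. Thus (b) and (e) pass to the limit.

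For $\lambda\notin\omega\cdot\Z^d$, the generators in \eqref{ODE} converge strongly, and they are uniformly bounded. By Duhamel's formula and dominated convergence, the solutions of \eqref{ODE} converge in $L^2$, locally uniformly in $\lambda$. Fatou's lemma gives (c) and (d). We also obtain (a) for $0<\omega\cdot n<\lambda$. The case $\omega\cdot n=\lambda$ follows by continuity in $\lambda$, and the case $\omega\cdot n=0$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $s=0$]
Let smooth data $u_0^j$ converge to $u_0$ in $L^2$. Apply (e), first choosing $g$ close to $u_0$ and then letting the indices tend to infinity. This shows that the solutions $u^j$ are Cauchy in $C([-T,T],L^2)$, and that their limit depends only on $u_0$. The limiting map still satisfies (e), so it is continuous. The group property and conservation of the $L^2$-norm pass to the limit. So does the equation, because $(u^j)^2\to u^2$ in $C([-T,T],L^1)$.
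\end{proof}

\begin{proof}[Proof of Corollary \ref{besi}]
The frequencies of finitely many trigonometric polynomials lie in a finitely generated subgroup of $\R$, which we may take to have rank at least two. A basis $\omega$ of this group lifts the polynomials isometrically to a torus. Enlarging the group pulls smooth solutions back to smooth solutions. By uniqueness, the solution on $\R$ does not depend on the lift.

Proposition \ref{stab} allows any period, so the proof of (e) applies with the same absolute constant when $|\omega|\neq1$. Thus (e) holds for all trigonometric polynomials on $\R$, and the preceding argument applies.
\end{proof}

\section{A-priori bound}\label{sec:apriori}

In this section $u_0$ is smooth, $s>s(\omega)$ and $t\ne0$. Proposition \ref{dioph} below shows that $s>\frac d2$.

\subsection{Local smoothing}

\begin{lemma}\label{LS}
Suppose $\partial_\lambda f=2itP_\lambda V_\lambda P_\lambda f+F$. For $M\ge1$ and continuous $W$,
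\[
|t|\Big(\int_0^{2M}\|W_\lambda P_\lambda f\|^2\,d\lambda\Big)^{1/2}\le\CC\|W\|_{(M)}\Big(\|f(0)\|+\int_0^{2M}\|F\|\,d\lambda\Big).
\]
\end{lemma}

\begin{proof}
The propagator of \eqref{ODE} is unitary. By Duhamel's formula and Minkowski's inequality, we may assume $F=0$. Normalize $\|f(0)\|=\|W\|_{(M)}=1$. In this proof, ``spectrum'' refers to the operator $D-\lambda$, unless $D$ is specified.

Choose a smooth function $0\le\psi\le1$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Write $\psi$ and $\psi'$ also for the operators $\psi(D-\lambda)$ and $\psi'(D-\lambda)$. Put
\[
p=P_\lambda f,\qquad h=\psi p=\psi f,\qquad l=p-h,\qquad\zeta(\lambda)=\|\la D-\lambda\ra^{-\alpha}p\|.
\]
By Proposition \ref{smooth}(c), $\int\zeta^2\le\CC$. The function $l$ has spectrum in $[0,2]$, so Lemma \ref{basic}(3) gives $\|W_\lambda l\|\lesssim\zeta$. It remains to estimate $W_\lambda h$.

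We have $\partial_\lambda h=2itV_\lambda h+R$, where
\[
R=-\psi'p+2it\big(\psi(V_\lambda p)-V_\lambda h\big)=-\psi'p+2itV_\lambda l-2it(1-\psi)(V_\lambda p).
\]
For a real multiplier $a=a(\lambda,\theta)$, this gives
\begin{equation}\label{mult}
\frac d{d\lambda}\la ah,h\ra=\la(\partial_\lambda a)h,h\ra+2\operatorname{Re}\la R,ah\ra.
\end{equation}
We apply \eqref{mult} twice, first for an averaged weight and then for $|W|^2$ itself.

Choose a function $\phi\sim\la x\ra^{-2}$ on $\R$ with $\hat\phi$ supported in $[-1,1]$. For example, convolve $\la x\ra^{-2}$ with a nonnegative band-limited Schwartz function. Let
\[
b(\theta)=\int\phi(x)|W(\theta+\omega x)|^2\,dx.
\]
Then $0\le b\lesssim1$, and the $D$-spectrum of $b$ lies in $[-1,1]$.

\emph{Step 1.} Take $a=\int_\lambda^{2M}b_\mu\,d\mu$. Then $\|a\|_{L^\infty}\lesssim\la t\ra/|t|$, and the $D$-spectrum of $a$ lies in $[-1,1]$. Let $Q=1_{[-3,3]}(D-\lambda)$. If $g=Qg$, then Lemma \ref{basic}(3) and \eqref{data} give
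\[
\|\la D-\lambda\ra^\alpha(V_\lambda g)\|\lesssim\sum_NN^\alpha\|\Delta_Nu_0\|_{(1)}\|g\|\le\CC\|g\|.
\]
By duality, $\|Q(V_\lambda p)\|+\|Q(V_\lambda h)\|\le\CC\zeta$. Now
\[
\la R,ah\ra=-\la a\psi'p,h\ra+2it\la al,V_\lambda h\ra-2it\la V_\lambda p,(1-\psi)(ah)\ra.
\]
The functions $a\psi'p$, $al$ and $(1-\psi)(ah)=(1-\psi)(aQh)$ all have spectrum in $[-3,3]$. Their norms are $O(\|a\|_{L^\infty}\zeta)$. Hence $|\la R,ah\ra|\le\CC\|a\|_{L^\infty}\zeta^2$. Integrating \eqref{mult}, we obtain
\begin{equation}\label{coarse}
\int_0^{2M}\la b_\lambda h,h\ra\,d\lambda\le\CC/|t|.
\end{equation}

\emph{Step 2.} Take $a=\int_\lambda^{2M}e^{\lambda-\mu}|W_\mu|^2\,d\mu$. Then $\partial_\lambda a=a-|W_\lambda|^2$. Since $e^{-|x|/2|t|}\lesssim\la t\ra^2\phi(x)$, we also have $0\le a\lesssim\la t\ra^2|t|^{-1}b_\lambda$. By \eqref{mult} and Cauchy--Schwarz,
\[
\int_0^{2M}\|W_\lambda h\|^2\,d\lambda\le\frac\CC{|t|}\Big(1+\int_0^{2M}\la b_\lambda h,h\ra+\la b_\lambda R,R\ra\,d\lambda\Big).
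\]
Multiplication by $\psi(\cdot-\lambda)$ is bounded on $H^{-1}(\R)$. So the operator $\psi$ is bounded on $L^2(\R,\phi\,dx)$, uniformly in $\lambda$. Moreover,
\[
\int b_\lambda|g|^2\,d\theta=\int|W_\lambda(\theta)|^2\int\phi(x)|g(\theta-\omega x)|^2\,dx\,d\theta.
\]
Thus $\psi$ is also bounded on $L^2(\T^d,b_\lambda\,d\theta)$. The first expression for $R$ now gives $\la b_\lambda R,R\ra\le\CC(\la b_\lambda h,h\ra+\zeta^2)$. With \eqref{coarse}, we conclude that $\int_0^{2M}\|W_\lambda h\|^2\,d\lambda\le\CC/t^2$.
\end{proof}

\subsection{Bilinear estimates}

Fix $s_0$ with $s(\omega)<s_0<s$. By \eqref{threshold},
\begin{equation}\label{count}
M\nu(M)\lesssim M^{2s_0-1}.
\end{equation}
For $f:[0,\infty)\to L^2$, define
\[
[f]_M=\sup\Big\{|t|\Big(\int_0^{2M}\|W_\lambda P_\lambda f\|^2\,d\lambda\Big)^{1/2}:W\in C(\T^d),\ \|W\|_{(M)}\le1\Big\}.
\]
This seminorm is invariant under translations of $\T^d$, so $[\Delta_Mf]_M\lesssim[f]_M$. With $v$ as in Proposition \ref{smooth}, put
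\[
\sigma_M=\sup_\lambda\|\Delta_Mv(\lambda)\|+[\Delta_Mv]_M,\qquad\Sigma=\sum_MM^{s_0}\sigma_M.
\]
Lemma \ref{LS} gives $\sigma_M\le\CC$.

\begin{lemma}\label{bilinear}
For continuous $W$ and $\Lambda>0$,
\begin{align}
|t|\int_0^\Lambda\|W_\lambda P_\lambda\Delta_Mv\|\,d\lambda&\le\Lambda^{1/2}\|W\|_{(M)}\sigma_M,\label{B1}\\
|t|\int_0^\infty\|W_\lambda P_\lambda\Delta_Mv\|\,d\lambda&\lesssim M^{s_0}\|W\|\,\sigma_M.\label{B2}
\end{align}
\end{lemma}

\begin{proof}
Since $P_\lambda\Delta_M=0$ for $\lambda\ge2M$, estimate \eqref{B1} is the Cauchy--Schwarz inequality.

Next, $|P_\lambda\Delta_Mv|^2$ has degree at most $L=4M$. It is therefore reproduced by the kernel $\prod_i(2F_{2L}-F_L)(\theta_i)$, where $F_L$ is the Fej\'er kernel. Let $\mathcal F=\prod_i(2F_{2L}+F_L)(\theta_i)$ and $\widetilde W=(\mathcal F*|W|^2)^{1/2}$. Then
\[
\|W_\lambda P_\lambda\Delta_Mv\|\le\|\widetilde W_\lambda P_\lambda\Delta_Mv\|.
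\]
By Lemma \ref{basic}(2) and \eqref{count}, $\|\widetilde W\|_{(M)}\lesssim M^{s_0-1/2}\|W\|$. Apply \eqref{B1} to $\widetilde W$ with $\Lambda=2M$.
\end{proof}

\subsection{Control of Sobolev norms}

\begin{proposition}\label{apriori}
For every $r>0$ and every smooth solution $\tilde u$,
\[
\|u(t)\|_{H^r}\le\CC(1+\|u_0\|_{H^r}),\qquad\|u(t)-\tilde u(t)\|\le\CC\|u_0-\tilde u_0\|.
\]
Here $\CC$ depends on the data only through $\|u_0\|_{H^s}$.
\end{proposition}

\begin{proof}
The function $\Delta_Mv$ solves \eqref{ODE} with the forcing term $2itP_\lambda[\Delta_M,V_\lambda]P_\lambda v$. By Proposition \ref{smooth}(d), this term is $O(M^{-k})$ in $L^2$ for every $k$. Lemma \ref{LS} then shows that $\Sigma$ and
\[
X_r=\Big(\sum_MM^{2r}\sigma_M^2\Big)^{1/2}
\]
are finite. To bound them, we split the range of $\lambda$ at $\Lambda=\eta M$, where $0<\eta<1$ is chosen below.

For $\lambda\ge\Lambda$ we have $v(\lambda)=(1-P_\Lambda)v(\Lambda)+v^\sharp(\lambda)$, where $v^\sharp$ solves \eqref{ODE} with $v^\sharp(\Lambda)=P_\Lambda v(\Lambda)$. On this range $P_\lambda v=P_\lambda v^\sharp$. By Proposition \ref{smooth}(a), $\|v^\sharp\|=\|P_\Lambda u(t)\|$. Apply Lemma \ref{LS} to $v^\sharp$, and also to $\Delta_Mv$ with its forcing term cut off at $\Lambda$. We obtain
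\begin{equation}\label{split}
\sigma_M\le\CC\Big(\|\Delta_Mu_0\|+|t|\int_0^\Lambda\big\|[\Delta_M,V_\lambda]P_\lambda v\big\|\,d\lambda+\|P_\Lambda u(t)\|\Big).
\end{equation}

Write $V=V^{\rm lo}+V^{\rm hi}$, with $V^{\rm lo}=\sum_{N\le M/16}\Delta_NV$. By \eqref{B2}, the contribution of $V^{\rm hi}$ to the middle term of \eqref{split} is $O(\|V^{\rm hi}\|\Sigma)$.

The commutator with $V^{\rm lo}$ involves only the pieces $\Delta_{M'}v$ with $M/4\le M'\le4M$. It satisfies
\[
\big\|[\Delta_M,V^{\rm lo}_\lambda]g\big\|\le\int|k_M(y)|\,\big\|(V^{\rm lo}-V^{\rm lo}(\cdot+y))_\lambda\,g\big\|\,dy.
\]
By Lemma \ref{basic}(2) and \eqref{count},
\begin{align*}
\|V^{\rm lo}-V^{\rm lo}(\cdot+y)\|_{(M')}&\lesssim|y|\sum_{N\le M/16}(M/N)^{1/2}\|\nabla\Delta_Nu_0\|_{(N)}\\
&\lesssim|y|M^{1/2}\sum_NN^{s_0}\|\Delta_Nu_0\|\lesssim|y|M^{1/2}\|u_0\|_{H^s}.
\end{align*}
Now use \eqref{B1} and $\int|k_M(y)||y|\,dy\lesssim M^{-1}$. Estimate \eqref{split} becomes
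\[
\sigma_M\le\CC\Big(\|\Delta_Mu_0\|+\eta^{1/2}\sum_{M/4\le M'\le4M}\sigma_{M'}+\Sigma\Big\|\sum_{N>M/16}\Delta_Nu_0\Big\|+\|P_{\eta M}u(t)\|\Big).
\]
Multiply by $M^r$ and take the $\ell^2$-norm. With Proposition \ref{smooth}(b), this yields
\[
X_r\le\CC\big(\eta^{1/2}X_r+(1+\Sigma)\|u_0\|_{H^r}+\eta^{-r}(1+\|u_0\|_{H^r})\big).
\]
Choosing $\eta=(2\CC)^{-2}$, we find
\begin{equation}\label{Xr}
X_r\le\CC(1+\Sigma)(1+\|u_0\|_{H^r}).
\end{equation}
Take $r=s$ and recall that $\sigma_M\le\CC$. For every $M_0\ge1$,
\[
\Sigma\le\CC M_0^{s_0}+CM_0^{s_0-s}X_s\le\CC M_0^{s_0}+\CC M_0^{s_0-s}(1+\Sigma).
\]
Taking $M_0=(2\CC)^{1/(s-s_0)}$ gives $\Sigma\le\CC$. By Proposition \ref{smooth}(a), $\|\Delta_Mu(t)\|\le2\sigma_M$. The first estimate now follows from \eqref{Xr}.

For the second, let $\tilde v$ be associated with $\tilde u$. The difference $\tilde v-v$ solves \eqref{ODE} with potential $\tilde V$ and forcing term $2itP_\lambda(\tilde V-V)_\lambda P_\lambda v$. Unitarity and \eqref{B2} give
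\[
\sup_\lambda\|\tilde v-v\|\lesssim(1+\Sigma)\|\tilde u_0-u_0\|.
\]
Proposition \ref{smooth}(a) completes the proof.
\end{proof}

\section{Finishing the proof}\label{sec:finish}

We pass to data in $H^s$ by the frequency envelope argument of \cite{Tao}.

\begin{proof}[Proof of Theorem \ref{main} for $s>s(\omega)$]
Let $u_0\in H^s$, and let $u$ be the solution constructed in Section \ref{sec:L2}. Estimates \eqref{growth} and \eqref{lip} follow from Proposition \ref{apriori} by approximation.

Let $u^M$ be the solution with data $u_0^M=\sum_{N\le M}\Delta_Nu_0$. By \eqref{lip} and Proposition \ref{apriori} with $r=s+1$,
\[
M^s\|\Delta_Mu(t)\|\lesssim M^s\|u(t)-u^M(t)\|+M^{-1}\|u^M(t)\|_{H^{s+1}}\le\CC\,c_M(u_0),
\]
where
\[
c_M(u_0)=M^s\|u_0-u_0^M\|+M^{-1}(1+\|u_0^M\|_{H^{s+1}}).
\]
By Schur's test, $u_0\mapsto(c_M(u_0))_M$ is continuous from $H^s$ to $\ell^2$. Hence the high-frequency tails of $u(t)$ tend to zero in $H^s$, uniformly for $|t|\le T$ and for $u_0$ in a compact subset of $H^s$. The map $(t,u_0)\mapsto u(t)$ is already known to be continuous into $L^2$. Therefore $u\in C([-T,T],H^s)$, and $u$ depends continuously on $u_0\in H^s$.
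\end{proof}

\section{Illposedness}\label{sec:ill}

Both parts of Theorem \ref{ill} use a fast wave riding on a slow background.

\begin{lemma}\label{approx}
Let $m\in\Z^d$ and $N=\omega\cdot m\ge1$. Let $a,b$ be real trigonometric polynomials with $D$-spectrum in $[-\rho,\rho]$, where $\rho\le1$. Assume $|a|,|b|\le\min(1,Q/N)$. Put
\[
z=be^{2itNa},\qquad\Psi=ze^{i(m\cdot\theta-tN^2)},\qquad w=a+2\operatorname{Re}(\Psi+\Psi^2/N).
\]
Then the solution with $u_0=w(0)$ satisfies
\[
\|u(t)-w(t)\|\lesssim_{Q,t}N\rho(\|a\|+\|b\|)+\|b\|_{L^\infty}^2\|b\|.
\]
\end{lemma}

\begin{proof}
Write $w=\sum_{|j|\le2}z_je^{ij(m\cdot\theta-tN^2)}$, with $z_0=a$, $z_1=z$, $z_2=z^2/N$ and $z_{-j}=\bar z_j$. By Bernstein's inequality,
\[
\|\partial_x^kz_j\|\lesssim\rho^k(\|a\|+\|b\|)\quad(k=1,2),\qquad\|\partial_xw\|_{L^\infty}\lesssim1.
\]
Consider the residual $\mathcal E=w_t+Hw_{xx}-\partial_x(w^2)$. On the $j$-th harmonic, replace $\partial_x$ by $ijN$ and $H\partial_x^2$ by $ij|j|N^2$. We have
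\[
\big|(\xi+\xi')|\xi+\xi'|-\xi|\xi|\big|\le2|\xi||\xi'|+|\xi'|^2,
\]
so these replacements cost $O(N\rho(\|a\|+\|b\|))$ in $L^2$. The coefficients of the harmonics $j=0,1,2,3,4$ then become
\[
0,\qquad-2i|z|^2z,\qquad0,\qquad-6iz^3,\qquad-4iz^4/N.
\]
Thus $\|\mathcal E\|$ obeys the bound claimed in the lemma. Finally,
\[
\frac d{dt}\|u-w\|\le\|\partial_xw\|_{L^\infty}\|u-w\|+\|\mathcal E\|,
\]
and Gronwall's inequality concludes the proof.
\end{proof}

By Dirichlet's theorem, there are arbitrarily long $n_0\in\Z^d$ with
\begin{equation}\label{slow}
|\omega\cdot n_0|\lesssim1/|n_0|.
\end{equation}

\begin{proof}[Proof of Theorem \ref{ill}(2)]
Fix $m$ with $N=\omega\cdot m\ge1$, and let $b$ be a small positive constant. Apply Lemma \ref{approx} with $a=0$, and then with $a=\cos(n_0\cdot\theta)$, where $n_0$ satisfies \eqref{slow}. The two data differ by $O(|n_0|^s)$ in $H^s$. As $|n_0|\to\infty$, the corresponding values of $\hat u(t,m)$ are
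\[
be^{-itN^2}+O(b^3)\qquad\text{and}\qquad be^{-itN^2}J_0(2tN)+O(b^3)+o(1).
\]
Here $J_0(y)=\frac1{2\pi}\int_0^{2\pi}e^{iy\cos\vartheta}\,d\vartheta$, which differs from $1$ for $y\ne0$. If $b$ is small, the two values stay apart.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ill}(1)]
We first choose a number $s_1\in(s,s+1)$. We also choose arbitrarily long vectors $n_0$ satisfying \eqref{slow}, together with symmetric sets $\mathcal B\subset\Z^d$. With $M=|n_0|$, these will satisfy
\begin{equation}\label{bohr}
\mathcal B\subset\{|n|\le M,\ |\omega\cdot n|\le1/M\},\qquad\#(\mathcal B+\mathcal B)\lesssim\#\mathcal B\sim M^{2s_1-2}.
\end{equation}
If $s<1$, take $s_1=1$ and $\mathcal B=\{0\}$.

If $s\ge1$, take $s<s_1<\min(s(\omega),s+1)$. Then $\nu(M)\ge M^{2s_1-2}$ for arbitrarily large $M$. Let $n_0$ be a longest vector counted by $\nu(M)$. Replacing $M$ by $|n_0|$ preserves the inequality. Now halve the convex body $\{|\xi|\le M,\ |\omega\cdot\xi|\le1/M\}$ repeatedly. By Lemma \ref{basic}(1), at some stage its set of lattice points satisfies \eqref{bohr}.

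Put $\beta=s+1-s_1\in(0,1)$ and $g=(\#\mathcal B)^{-1}\sum_{n\in\mathcal B}e^{in\cdot\theta}$. Then $g$ is real, $|g|\le1$, and $M^{-\beta}\|g\|\sim M^{-s}$. The Fourier coefficients of $g^2$ sum to $1$, so Cauchy--Schwarz gives
\[
\|g^2\|^2\ge1/\#(\mathcal B+\mathcal B)\gtrsim\|g\|^2.
\]
Let $h=g\cos(Kn_0\cdot\theta)$, where $K>2$ is an integer. Since $g^4$ has degree at most $4M$,
\[
\|g\nabla h\|\ge KM\|g^2\sin(Kn_0\cdot\theta)\|-\|g\nabla g\|\ge2^{-1/2}KM\|g^2\|-M\|g\|.
\]
Fix $K=K(d)$ so large that $\|g\nabla h\|\ge M\|g\|$.

Given a small $\eps$ and a large $Q$, set
\[
b=\eps M^{-\beta}g,\qquad a=\eps M^{-\beta}h.
\]
Choose $m\in\Z^d$ within distance $\sqrt d$ of $Q\eps^{-1}M^\beta\omega$, and let $M\to\infty$. Then $|m|=o(M)$, $N\to\infty$, $N\eps M^{-\beta}\to Q$ and $\rho=O(1/M)$. In particular, $N\rho\to0$ and $\|b\|_{L^\infty}\to0$. Lemma \ref{approx} gives $\|u(t)-w(t)\|=o(\|b\|)$.

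Below, implicit constants are independent of $\eps$, $Q$ and $M$. The datum $w(0)$ has degree $O(M)$ and $L^2$-norm $O(\eps M^{-s})$. Hence $\|u_0\|_{H^s}\lesssim\eps$.

At time $t$ we have $z=be^{\pm i\Gamma h}$, where $\Gamma=2|t|N\eps M^{-\beta}\to2|t|Q$. For large $Q$,
\[
\|\nabla z\|\ge\Gamma\|b\nabla h\|-\|\nabla b\|\ge\tfrac12\Gamma M\|b\|,\qquad\|\nabla^2z\|\lesssim(\Gamma M)^2\|b\|.
\]
Let $z^{\rm hi}$ be the part of $z$ with $|n|\ge\Gamma M/4$. Then
\[
\|\nabla z\|\le\tfrac14\Gamma M\|b\|+\|z^{\rm hi}\|^{1/2}\|\nabla^2z\|^{1/2},
\]
and so $\|z^{\rm hi}\|\gtrsim\|b\|$. Since $|m|=o(M)$, the part of $\Psi$ with $|n|\ge\Gamma M/8$ also has norm $\gtrsim\|b\|$.

Next, $\|(1-P_0)\Psi\|+\|P_0\bar\Psi\|\le2N^{-1}\|Dz\|=o(\|b\|)$, and $\|\Psi^2\|=o(\|b\|)$. Therefore
\[
P_0u(t)=P_0a+\Psi+o(\|b\|)\quad\text{in }L^2.
\]
The degree of $a$ is at most $(K+1)M$, which is less than $\Gamma M/8$ for large $Q$. We conclude that
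\[
\|u(t)\|_{H^s}\gtrsim(\Gamma M)^s\|b\|\sim\eps(|t|Q)^s.
\]
As $\eps$ and $Q$ are arbitrary, the theorem follows.
\end{proof}

\section{Diophantine conditions}\label{sec:dioph}

\begin{proposition}\label{dioph}
For every $\omega$ we have $\frac d2\le s(\omega)\le\frac{d+1}2$. The lower value is taken for almost every $\omega$, and the upper value on a residual set. If $d=2$ and $\omega_1/\omega_2$ is irrational with irrationality measure $\mu$, then $s(\omega)=\frac32-\frac1\mu$.
\end{proposition}

\begin{proof}
A slab of bounded width contains $O(M^{d-1})$ lattice points with $|n|\le M$. This gives the upper bound. For the lower bound, there are $\sim M^d$ points with $|n|\le M/2$, and their values $\omega\cdot n$ fall into $O(M^2)$ intervals of length $1/M$. Taking differences within the most populated interval gives $\nu(M)\gtrsim M^{d-2}$.

The set of unit vectors with $|\omega\cdot n|\le1/M$ has measure $O(1/(M|n|))$. So the average of $\nu(M)$ over the sphere is $O(M^{d-2})$. The Borel--Cantelli lemma along dyadic $M$, together with Lemma \ref{basic}(1), gives $s(\omega)=\frac d2$ almost everywhere.

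For rational $\omega$ there are $\gtrsim_\omega M^{d-1}$ points with $|n|\le M$ and $\omega\cdot n=0$. For fixed $M$, they remain counted under small perturbations of $\omega$. Hence, for each $k$, the set of $\omega$ with $\nu(M)>M^{d-1-1/k}$ for some $M>k$ contains a dense open set. On the intersection of these sets, $s(\omega)=\frac{d+1}2$.

Now let $d=2$. Recall that $\mu$ is the supremum of all $\tau$ for which $|\omega\cdot n|\le|n|^{1-\tau}$ has infinitely many solutions. Suppose $n$ is such a solution with $\tau\ge2$, and let $M=|n|^{\tau/2}$. Then $\nu(M)$ counts all multiples $jn$ with $|j|\le M^{1-2/\tau}$. Together with $s(\omega)\ge1$, this gives $s(\omega)\ge\frac32-\frac1\mu$.

For the converse we may assume $\mu<\infty$. By Lemma \ref{basic}(1), $\nu(M)$ is comparable to the number of lattice points with $|n|\le M$ and $|\omega\cdot n|\le1/(4M)$. Any two such points have determinant at most $\frac12$ in absolute value, so they are collinear. These points are therefore the multiples $jn_1$, $|j|\le J$, of one vector $n_1$. If $J\ge1$ and $\tau>\mu$, then
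\[
\frac1M\ge J|\omega\cdot n_1|\gtrsim J|n_1|^{1-\tau}\ge J(M/J)^{1-\tau}.
\]
Thus $J\lesssim M^{1-2/\tau}$. Letting $\tau$ decrease to $\mu$ gives $s(\omega)\le\frac32-\frac1\mu$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} S. Aitzhan and D. M. Ambrose, \emph{Local well-posedness of the Benjamin--Ono equation with spatially quasiperiodic data}, arXiv:2412.12457.

\bibitem{Ben} T. B. Benjamin, \emph{Internal waves of permanent form in fluids of great depth}, J. Fluid Mech. \textbf{29} (1967), 559--592.

\bibitem{GGM} L. Gassot, P. G\'erard and P. D. Miller, \emph{An explicit formula for the solution of the Benjamin--Ono equation and its applications}, arXiv:2610.00770.

\bibitem{G} P. G\'erard, \emph{An explicit formula for the Benjamin--Ono equation}, Tunis. J. Math. \textbf{5} (2023), 593--603; arXiv:2212.03139.

\bibitem{GKT} P. G\'erard, T. Kappeler and P. Topalov, \emph{Sharp well-posedness results of the Benjamin--Ono equation in $H^s(\T,\R)$ and qualitative properties of its solutions}, Acta Math. \textbf{231} (2023), 31--88.

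\bibitem{Kato} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg--de Vries equation}, in: Studies in Applied Mathematics, Adv. Math. Suppl. Stud. \textbf{8}, Academic Press, 1983, 93--128.

\bibitem{KLV} R. Killip, T. Laurens and M. Vi\c{s}an, \emph{Sharp well-posedness for the Benjamin--Ono equation}, Invent. Math. \textbf{236} (2024), 999--1054.

\bibitem{KT} H. Koch and N. Tzvetkov, \emph{Nonlinear wave interactions for the Benjamin--Ono equation}, Int. Math. Res. Not. (2005), 1833--1847.

\bibitem{LT} E. H. Lieb and W. E. Thirring, \emph{Bound for the kinetic energy of fermions which proves the stability of matter}, Phys. Rev. Lett. \textbf{35} (1975), 687--689.

\bibitem{Pap} H. Papenburg, \emph{The Benjamin--Ono equation with quasi-periodic data}, arXiv:2510.23599.

\bibitem{Rum} M. Rumin, \emph{Balanced distribution-energy inequalities and related entropy bounds}, Duke Math. J. \textbf{160} (2011), 567--597.

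\bibitem{Sch} R. Schippa, \emph{Low-regularity well-posedness for dispersive equations with derivative nonlinearity and quasi-periodic initial data}, arXiv:2608.09470.

\bibitem{Tao} T. Tao, \emph{Global well-posedness of the Benjamin--Ono equation in $H^1(\mathbf R)$}, J. Hyperbolic Differ. Equ. \textbf{1} (2004), 27--49.

\bibitem{Wang} Y. Wang, \emph{Long time well-posedness for the Benjamin--Ono equation with quasi-periodic initial data}, arXiv:2606.01778.

\end{thebibliography}

\end{document}
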